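\documentclass{amsart}
\title[Flat surfaces in the 3-sphere]{Antipodal points and self-intersections
of flat surfaces in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\Z}{\boldsymbol{Z}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\begin{document}

\begin{abstract}
We prove that every complete flat surface immersed in the unit
$3$-sphere has extrinsic diameter $\pi$. In particular, each immersed
flat torus contains a pair of antipodal points. This settles the
diameter conjecture and shows that all Clifford tori are rigid.
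We also prove that no isometric immersion of the Euclidean plane into
the $3$-sphere is injective. Both results come from singular surfaces
formed by the chords of the asymptotic curves. The first rests on a
Gauss-Bonnet type formula for a positive semi-definite metric on
these surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $S^3$ be the unit sphere in $\R^4$, and $f:M^2\to S^3$ a
$C^\infty$-immersion of a connected $2$-manifold. We call $f$ a
{\it flat surface} if its induced metric has zero Gaussian curvature.
The {\it extrinsic diameter} of $f$ is the supremum of the spherical
distances between points of $f(M^2)$. For compact $M^2$, it equals
$\pi$ exactly when the image contains two antipodal points. The
simplest examples are the {\it Clifford tori}, namely the surfaces
congruent to
\[
 S^1(\cos r)\times S^1(\sin r)\qquad (0<r<\pi/2).
\]
A Clifford torus is called {\it rigid} if each of its isometric
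immersions into $S^3$ is the restriction of an isometry of $S^3$.

Kitagawa \cite{K1} gave a construction of all flat tori in $S^3$, and
proved in \cite{K2} that the embedded ones are invariant under the
antipodal map. Enomoto, Kitagawa and Weiner \cite{EKW} showed that an
isometric immersion of a Clifford torus with extrinsic diameter $\pi$
is the standard one. This led to the {\it diameter conjecture}: every
immersed flat torus has extrinsic diameter $\pi$. Kitagawa and Umehara
\cite{KU} proved it when the mean curvature does not change sign.
Enomoto, Kitagawa and Umehara \cite{EKU} proved it under a topological
condition on the Hopf projections of the asymptotic curves. We remove
these hypotheses, and compactness as well.

\begin{Thm}\label{thm:A}
Every complete flat surface in $S^3$ has extrinsic diameter $\pi$.
\end{Thm}

\begin{Cor}\label{cor:rigid}
A flat torus isometrically immersed in $S^3$ has intrinsic diameter at
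least $\pi$. Equality holds only if the immersion is an isometry onto
a Clifford torus. In particular, all Clifford tori are rigid.
\end{Cor}

There are injective complete flat tori and cylinders in $S^3$, for
example the inverse images of suitable simple curves under the Hopf
fibration. Whether there is also an injective complete flat plane is
a question going back to Spivak \cite{Sp}. It was studied by Dadok and
Sha \cite{DS}; see also the survey \cite{G}. To our knowledge it has
remained open. We answer it with no assumption on the second
fundamental form.

\begin{Thm}\label{thm:B}
No isometric immersion of the Euclidean plane into $S^3$ is injective.
\end{Thm}

Theorem~\ref{thm:GB} resembles formulas of Hasegawa, Honda, Naokawa, Saji,
Umehara and Yamada \cite{HHNSUY}. They study a surface with
singularities through its positive semi-definite metric and its signed
area element $d\hat A$, and express the integral of $K\,d\hat A$ by
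topological data. Although our flat surfaces are regular, the chords of
their asymptotic curves form singular surfaces. For these
our integral is a mapping degree, as in Gauss's linking
integral. The point is that it counts certain crossings of a spherical
curve, {\it all with the same sign}. The use of Hopf projections and of
their simple loops comes from \cite{K1,KU}.

In Section~\ref{sec:chord}, we introduce the chord surfaces. In
Section~\ref{sec:GB}, we prove the counting formula,
Theorem~\ref{thm:A} and Corollary~\ref{cor:rigid}.
Section~\ref{sec:ret} describes how an asymptotic curve of an injective
flat plane would return close to itself, and Section~\ref{sec:plane}
derives Theorem~\ref{thm:B}. The classical representation of flat
surfaces is recalled in the appendix.

\section{Horizontal curves and chord surfaces}\label{sec:chord}

We regard $S^3$ as the group of unit quaternions $g=w+xi+yj+zk$, and
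$S^2$ as the set of the imaginary ones. We set
\[
 P:=\R i+\R j,\qquad \Pi(g):=xi+yj,
\]
and write $c\times c'=\det(c,c')k$ for $c,c'\in P$.

\begin{Def}
A regular curve $a:\R\to S^3$ is {\it horizontal} if its
{\it velocity} $c_a:=a^{-1}a'$ lies in $P$. Unless otherwise stated,
$|c_a|=1$. The elements
\[
 a[s,s']:=a(s)^{-1}a(s')
\]
are the {\it chords} of $a$, and their set $D_a$ is the
{\it chord surface}. Two horizontal curves form a {\it regular pair}
if $c_a(s)$ and $c_b(t)$ are linearly independent for all $s,t$.
\end{Def}

The set $D_a$ is path connected and contains $1$. Up to a covering,
each complete flat surface and its unit normal are given by
\begin{equation}\label{eq:f}
 f(s,t)=a(s)b(t)^{-1},\qquad \nu(s,t)=a(s)\,k\,b(t)^{-1}
\end{equation}
for a regular pair (Fact~\ref{fact:BS}). Then
\begin{equation}\label{eq:dist}
 |f(s,t)\pm f(s',t')|=\bigl|a[s,s']\pm b[t,t']\bigr|.
\end{equation}
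We may exchange $a$ and $b$, reverse either of them, translate either
on the left, and rotate $P$ by conjugating both with $\exp(\theta k)$.

Let $C_a\subset P$ be the closed cone spanned by the values of $c_a$.
For a regular pair, the directions of $c_a$ and $c_b$ fill disjoint
intervals of the projective line. Hence {\it the angles of $C_a$ and
$C_b$ have sum at most $\pi$}, and no interior vector of one cone is
parallel to a non-zero vector of the other.

If $c_b=pi+qj$, the derivatives of $g=b[t,t']$ with respect to $t'$ are
\begin{equation}\label{eq:ode}
 w'=-xp-yq,\quad x'=wp-zq,\quad y'=wq+zp,\quad z'=xq-yp,
\end{equation}
where $p,q$ are evaluated at $t'$. Moreover, $\partial_tg=-c_b(t)g$.

\begin{Prop}\label{prop:half}
Suppose that the angle of $C_b$ lies in $(0,\pi/2]$. Then for each
$\epsilon>0$ there is a unit vector $e$ in the interior of $C_b$ whose
distance from $D_b$ is less than $\epsilon$.
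\end{Prop}

\begin{proof}
We first assume that the angle is less than $\pi/2$, and rotate $P$ so
that $p,q>0$. Fix $t$, consider $g=b[t,t']$ for $t'>t$, and set
$\mu_\pm:=xy\pm wz$. As long as $w>0$, \eqref{eq:ode} gives
\begin{align*}
 \mu_+'&=\frac{2q}{w}\bigl(x(w^2+y^2)-y\mu_+\bigr),&
 \Bigl(\arctan\frac xw\Bigr)'&=p+\frac{q\,\mu_-}{w^2+x^2},\\
 \mu_-'&=\frac{2p}{w}\bigl(y(w^2+x^2)-x\mu_-\bigr),&
 \Bigl(\arctan\frac yw\Bigr)'&=q+\frac{p\,\mu_+}{w^2+y^2}.
\end{align*}
We have $x,y>0$ for $t'$ near $t$. The linear equations on the left
show that $\mu_\pm>0$ as long as $w,x,y>0$. The equations on the right
then show that $x/w$ and $y/w$ increase. So $x,y>0$ as long as $w>0$.
Since $p+q\ge1$, they also show that $w$ has a first zero
$\tau(t)\le t+\pi$.

At this zero, $x,y\ge0$. They do not both vanish. Otherwise $g=\pm k$
and $(x',y')=\pm(-q,p)$, so that one of $x,y$ would be negative just
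before $\tau(t)$. Hence $\partial_{t'}w<0<\partial_tw$ at
$(t,\tau(t))$. Therefore $\tau$ is smooth and $\tau'>0$.

The curve $v(t):=b[t,\tau(t)]=xi+yj+zk$ in $S^2$ satisfies
\[
 v'=v\times m,\qquad m=m_1i+m_2j:=c_b(t)+\tau'(t)\,c_b(\tau(t)).
\]
In particular,
\[
 \frac{d}{dt}(y-x)=z\,(m_1+m_2),\qquad m_1+m_2\ge1.
\]
As $y-x$ is bounded, we get $\inf_t|z|=0$. Furthermore, $\Pi v(t)$
lies in each closed quadrant whose interior contains
$C_b\setminus\{0\}$, because $\tau$ does not depend on our rotation of
$P$. Thus $\Pi v(t)\in C_b$. So there are chords with $|t'-t|\le\pi$
arbitrarily close to unit vectors of $C_b$.

In general, we contract the angle function of $c_b$ slightly towards
the bisector of $C_b$. This gives a horizontal curve $\hat b$ with
$|c_{\hat b}-c_b|\le\epsilon/(2\pi)$, such that
$C_{\hat b}\setminus\{0\}$ lies in the interior of $C_b$. For
$|t'-t|\le\pi$, the chords of $b$ and $\hat b$ differ by at most
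$\epsilon/2$. It remains to apply the first part to $\hat b$.
\end{proof}

\section{A Gauss-Bonnet formula for chord surfaces}\label{sec:GB}

Let $e\in P$ be a unit vector, and $a$ a horizontal curve, not
necessarily of unit speed, such that $\lambda:=\det(c_a,e)$ never
vanishes. Its Hopf projection is a regular curve in $S^2$:
\begin{equation}\label{eq:hopf}
 \gamma:=aea^{-1},\qquad \gamma'=2\lambda\,aka^{-1}.
\end{equation}
So $a$ is a lift of the moving frame of $\gamma$ under the covering
$S^3\to\operatorname{SO}(3)$. Conversely, the lift of the frame of any
regular spherical curve is such a horizontal curve.

Suppose that $a$ is closed, and let $T^2$ be the torus of pairs of
parameters $(s,s')$. We set
\[
 \Psi:T^2\ni(s,s')\longmapsto -a[s,s']\in S^3.
\]

\begin{Def}
A pair $(s,s')$ is an {\it odd crossing} if
$\Psi(s,s')=\exp(\theta e)$ for some $\theta\in[0,\pi/2]$.
\end{Def}

\begin{Lemma}\label{lem:odd}
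There is at least one odd crossing.
\end{Lemma}

\begin{proof}
Take $s<s'$ with $\gamma(s)=\gamma(s')$ and $s'-s$ minimal. Then
$\gamma|_{[s,s']}$ is a simple loop. The chord $a[s,s']$ commutes with
$e$, so $\Psi(s,s')=\exp(\theta e)$ with $|\theta|\le\pi$. Exchanging
$s$ and $s'$ changes the sign of $\theta$, so it suffices to show
$|\theta|\le\pi/2$.

If the tangent vectors at the two ends are opposite, then
$|\theta|=\pi/2$. Otherwise the loop has an exterior angle
$\psi\in(-\pi,\pi)$, and rounding the corner gives a simple closed
regular curve. By Hopf's Umlaufsatz, the frame of such a curve is a
non-contractible loop in $\operatorname{SO}(3)$. Hence
$a(s')\exp(\psi e/2)=-a(s)$, and $\theta=-\psi/2$.
\end{proof}

Assume for the moment that $\Psi$ omits $1$ and $e$. We identify $S^3$
with $\R^3\cup\{\infty\}$ by a M\"obius transformation sending $1$ to
$0$ and $e$ to $\infty$. Let $\Phi:T^2\to S^2$ be the radial
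projection of $\Psi$. It is a frontal with unit normal $\Phi$, so
$d\Phi\cdot d\Phi$ is a co-orientable frontal metric in the sense of
\cite[Section 2]{HHNSUY}. Its Gaussian curvature is $K=1$ on the
regular set. Its signed area element $d\hat A$ is the pull-back of the
area form of $S^2$.

\begin{Thm}\label{thm:GB}
If $\Psi$ omits $1$ and $e$, then the number $N$ of odd crossings is
finite, and
\[
 \left|\int_{T^2}K\,d\hat A\right|=4\pi N.
\]
\end{Thm}

\begin{proof}
The integral is $4\pi\deg\Phi$. The arc
$\{\exp(\theta e)\,;\,0<\theta<\pi/2\}$ becomes a ray from the origin,
so the odd crossings form a fiber of $\Phi$. It suffices to show that
$\Psi$ meets this arc transversally and always with the same sign.

The arc lies in a fiber of the submersion $h(g):=geg^{-1}$, and
\[
 h\circ\Psi=a(s)^{-1}\gamma(s')a(s).
\]
At an odd crossing we have
\[
 (h\circ\Psi)_s=-2\lambda(s)k,\qquad
 (h\circ\Psi)_{s'}=2\lambda(s')(\cos2\theta\,k+\sin2\theta\,e\times k).
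\]
With respect to the basis $(k,e\times k)$, the signed area density is
\[
 -4\lambda(s)\lambda(s')\sin2\theta,
\]
which is negative.
\end{proof}

\begin{Cor}\label{cor:sep}
Every path in $S^3$ from $1$ to $e$ meets $-D_a$.
\end{Cor}

\begin{proof}
Otherwise $0$ is joined to $\infty$ in the complement of $\Psi(T^2)$.
Moving the center of projection along this path, we get $\deg\Phi=0$.
This contradicts Theorem~\ref{thm:GB} and Lemma~\ref{lem:odd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $f$ as in \eqref{eq:f}, where the angle of $C_b$ is at most
$\pi/2$. If $c_b$ is constant, then $f(s,t+\pi)=-f(s,t)$. Otherwise,
fix $\epsilon>0$ and take $e$ as in Proposition~\ref{prop:half}. Since
$e$ is interior to $C_b$, the function $\lambda$ is bounded away from
zero. So is the speed of the curve $\gamma$ in \eqref{eq:hopf}.

We close up an arc of $a$. Take $s_n$ with $s_{n+1}-s_n\ge1$ such that
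$a(s_n)$ converges. Take paths $h_n:[s_n,s_{n+1}]\to S^3$ from $1$ to
$a(s_n)a(s_{n+1})^{-1}$ which are constant near the ends and satisfy
$|h_n-1|+|h_n'|\to0$ uniformly. For large $n$, the curve
$h_n\gamma h_n^{-1}$ is regular and has the same frame at its two
ends. Its frame is uniformly close to that of $\gamma$. After
smoothing, it lifts to a horizontal curve $\hat a$ which is
$\epsilon$-close to $a|_{[s_n,s_{n+1}]}$. The ends of $\hat a$ agree
up to sign and are close to each other. Thus $\hat a$ is closed.

There is a path from $1$ to $e$ in the $\epsilon$-neighborhood of
$D_b$. By Corollary~\ref{cor:sep}, it meets $-D_{\hat a}$. So the
distance between $D_b$ and $-D_a$ is at most $3\epsilon$. As
$\epsilon$ is arbitrary, \eqref{eq:dist} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
The argument is a variant of that in \cite{EKW}. Let
$M^2=\R^2/\Gamma$. By Theorem~\ref{thm:A}, there are points with
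$f(o)=-f(o')$, and their distance in $M^2$ is at least $\pi$.

Suppose that $M^2$ has diameter $\pi$. Then $o$ is a farthest point
from $o'$, so it is a vertex of the Voronoi cell of $o'$. Hence at
least three geodesics of length $\pi$ run from $o$ to $o'$. They are
mapped to great semicircles, so they are asymptotic curves. There are
only two asymptotic lines at $o$. So the initial unit vectors include
$X,-X,Y$ with $X,Y$ independent. Then $2\pi X$ and $\pi(X\pm Y)$
belong to $\Gamma$, and $-Y$ is an initial vector too.

Thus both asymptotic curves through $o$ are closed geodesics mapped to
great circles. This means that $c_a$ and $c_b$ are constant, and the
image of $f$ is a Clifford torus. By \eqref{eq:dist}, its period
lattice is generated by $\pi(X\pm Y)$. So $f$ is injective on $M^2$.

Finally, each Clifford torus has intrinsic diameter $\pi$, isometric
Clifford tori are congruent, and all their isometries extend to $S^3$.
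This gives the rigidity.
\end{proof}

\begin{Rmk}
Theorem~\ref{thm:A} fails if singularities are allowed. A small
figure-eight in $S^2$ with zero signed area lifts, under
$g\mapsto gkg^{-1}$, to a small closed horizontal curve. Two such
curves give, by \eqref{eq:f}, a compact flat wave front of arbitrarily
small diameter.
\end{Rmk}

\section{Returns of horizontal curves}\label{sec:ret}

From now on, we assume that $(a,b)$ is a regular pair for which
$f=ab^{-1}$ is injective on $\R^2$. By \eqref{eq:dist}, this means that
\begin{equation}\label{eq:inj}
 a[s,s']=b[t,t']\quad\text{only if}\quad s=s'\text{ and }t=t'.
\end{equation}
We shall reach a contradiction at the end of Section~\ref{sec:plane}.

Both curves are injective, so $c_a$ and $c_b$ are not constant. Thus
the angles of both cones lie in $(0,\pi)$. Hence there is $\kappa>0$
such that
\begin{equation}\label{eq:short}
 \Bigl|\int_s^{s'}c_a\Bigr|\ge\kappa|s'-s|,\qquad
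 a[s,s']=1+\int_s^{s'}c_a+O(|s'-s|^2)
\end{equation}
uniformly, and likewise for $b$. We rotate $P$ so that $j=c_a(s_*)$ is
interior to $C_a$ for some $s_*$. Reversing $b$ if necessary, we have
$c_b=pi+qj$ with $p\ge p_0>0$.

Whenever $g=b[t,t']$ is near $1$, its coordinate $x$ satisfies
\begin{equation}\label{eq:mono}
 p_0/2\le\partial_{t'}x\le1,\qquad p_0/2\le-\partial_tx\le1.
\end{equation}

\begin{Def}
Let $\delta>0$ be small. A {\it $\delta$-return} is a smooth function
$\phi$ on an interval such that $\phi(t)>t$, and such that
$g(t):=b[t,\phi(t)]$ satisfies $x=0$ and $|g-1|\le\delta$.
\end{Def}

By \eqref{eq:mono}, a return can be continued uniquely as long as $g$
stays near $1$, and it never meets the solution $t'=t$. By
\eqref{eq:ode}, it satisfies
\begin{equation}\label{eq:ret}
 \frac{p_0}2\le\phi'\le\frac2{p_0},\qquad
 |g'|\le C_1:=1+\frac2{p_0},\qquad
 z'=-y\bigl(p+\phi'\cdot p\circ\phi\bigr).
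\end{equation}
We shall use the {\it Poincar\'e-Miranda theorem}: a continuous map of
a $3$-dimensional box into $\R^3$ has a zero if each component has
opposite signs on the corresponding pair of opposite faces.

\begin{Lemma}\label{lem:z}
Set $\kappa_1:=p_0/(8C_1)$. If $\delta$ is sufficiently small, then
$|z|>\kappa_1y^2$ along each $\delta$-return.
\end{Lemma}

\begin{proof}
Suppose that $|z|\le\kappa_1\theta^2$ at $t_1$, where
$\theta:=|y(t_1)|\le\delta$. As $b$ is injective, $\theta>0$. Continue
$\phi$ to the interval $|t-t_1|\le\theta/(2C_1)$. By \eqref{eq:ret},
we have $\theta/2\le|y|\le3\theta/2$ there. At the two ends, $z$ has
opposite signs and $|z|\ge\kappa_1\theta^2$.

For these $t$, consider the imaginary part of
\[
 b[t,\phi(t)+\sigma]-a[s_*,s_*+u]
 \qquad(|\sigma|\le C_2\theta^2,\ |u|\le2\theta).
\]
By \eqref{eq:ode}, the second chord has the coordinates
\[
 x=O(u^2),\qquad y=u+O(u^2),\qquad z=O(u^3).
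\]
For the first chord, $x$ has the sign of $\sigma$ and
$|x|\ge p_0|\sigma|/2$. Varying $\sigma$ changes its coordinate $y$ by
$O(\theta^2)$ and its coordinate $z$ by $O(\theta^3)$.

Take $C_2$ large and then $\delta$ small. The $x$-, $y$- and
$z$-components of the difference then have opposite signs on the
opposite faces in $\sigma$, $u$ and $t$, respectively. So the two
chords coincide somewhere in the box. Their common value has $y\ne0$,
which contradicts \eqref{eq:inj}.
\end{proof}

\begin{Lemma}\label{lem:myers}
If $\delta$ is sufficiently small, each $\delta$-return defined on a
half-line $[t_0,\infty)$ satisfies $\liminf_{t\to\infty}|g(t)-1|=0$.
\end{Lemma}

\begin{proof}
Otherwise, by Lemma~\ref{lem:z}, $z$ has constant sign and is bounded
away from zero. The curve $\gamma:=bjb^{-1}$ satisfies
\[
 \gamma'=2p\,bkb^{-1},\qquad
 \gamma\circ\phi-\gamma=-2z\,b(wi+zj-yk)b^{-1}.
\]
On the strip $[t_0,\infty)\times[0,1]$, let $G(t,u)\in S^2$ be the
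radial projection of $(1-u)\gamma(t)+u\gamma(\phi(t))$. The directions
of $G_t$ and $G_u$ are close to those of $bkb^{-1}$ and $-z\,bib^{-1}$,
and their lengths are bounded below. So $G$ is an immersion, and its
induced metric is at least a constant multiple of $dt^2+du^2$.

Identifying $(t,1)$ with $(\phi(t),0)$, we get a surface $Y$ with
compact boundary. The identification is compatible with the
orientation, so $G$ induces a local homeomorphism of the interior of
$Y$ into $S^2$. This gives $Y$ a metric of curvature $1$ and infinite
area. A path of finite length crosses the middle half of the strip
only finitely many times. Since $\phi$ is bi-Lipschitz, such a path
converges. Thus $Y$ is complete and non-compact.

Take a point of $Y$ at distance greater than $\pi$ from the boundary.
A shortest path to the boundary contains an interior geodesic of
length greater than $\pi$. As in Bonnet's theorem, such a geodesic is
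not minimizing, a contradiction.
\end{proof}

\begin{Prop}\label{prop:ret}
For $L>0$ and sufficiently small $\delta>0$, there are
$\delta$-returns $\phi_m:J_m\to\R$ and times $t_m^0,t_m^1$ such that
$J_m$ contains $[t^0_m-L,t^0_m]$ and $[t^1_m-L,t^1_m]$, and
\[
 \lim_{m\to\infty}g_m(t_m^0)=1,\qquad \inf_m|g_m(t_m^1)-1|>0.
\]
\end{Prop}

\begin{proof}
If a $\delta$-return is defined on some $[t_0,\infty)$, we use it for
all $m$. We set $t^1_m:=t_0+L$ and take $t_m^0$ from
Lemma~\ref{lem:myers}.

Otherwise, take $t^0_m$ with $t^0_{m+1}-t^0_m\ge1$ such that
$b(t_m^0+\cdot)$ converges locally uniformly. For large $m$,
\eqref{eq:mono} gives returns
$\phi_m(t)=t+t^0_{m+1}-t^0_m+o(1)$ on $[t_m^0-L,t_m^0]$, with
$g_m\to1$. We continue $\phi_m$ forward until $|g_m-1|=\delta$, and
call that time $t_m^1$.
\end{proof}

\section{Self-intersections of flat planes}\label{sec:plane}

We say that $a$ {\it accumulates on a great circle} if, after a left
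translation, $a(s_n+\sigma)\to\exp(\sigma e)$ locally uniformly in
$\sigma$, for a unit vector $e\in P$ and a sequence with
$|s_n|\to\infty$.

\begin{Prop}\label{prop:circle}
The curves $a$ and $b$ cannot both accumulate on great circles.
\end{Prop}

\begin{proof}
Suppose that $a(s_n+\sigma)\to\exp(\sigma e)$ and
$b(t_n+\tau)\to\exp(\tau e')$, and set
$\chi(g):=\langle geg^{-1},e'\rangle$. The level sets of $\chi$ are
the orbits of the action
\[
 g\longmapsto\exp(\tau e')\,g\,\exp(\sigma e).
\]
On the universal covering of $\{|\chi|<1\}$, there are coordinates
$(\sigma,\tau,\chi)$ in which this action is by translations. The
Poincar\'e-Miranda theorem, applied on a large box, gives the following
statement.

\begin{itemize}
\item[$(*)$] Let $|\chi(g_0)|<1$, and let $g(r)$ be a path on which
$\chi-\chi(g_0)$ takes both signs. Let $X_n(\tau)\to\exp(\tau e')$ and
$Y_n(\sigma)\to\exp(\sigma e)$ be locally uniformly convergent
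sequences of curves. Then for large $n$, the equation
$X_n(\tau)g(r)Y_n(\sigma)=g_0$ has a solution in a fixed compact box.
\end{itemize}

We set
\[
 \chi_a(s):=\chi(a(s)^{-1})-\chi(1),\qquad
 \chi_b(t):=\chi(b(t))-\chi(1).
\]
They tend to zero along $s_n$ and $t_n$, respectively.

Neither vanishes identically. Indeed, suppose that $\chi_a=0$. The
curve $\zeta:=a^{-1}ea$ satisfies $\zeta'=2\zeta\times c_a$, so
$\langle\zeta,k\rangle\det(c_a,e')=0$. On the non-empty open set where
$\det(c_a,e')\ne0$, we get $\langle\zeta,k\rangle=0$. Differentiating
once more gives $\zeta=\pm c_a$, and hence $\zeta'=0$. So $c_a$ is
locally constant on this set, and by continuity it is constant. This
is impossible. The same argument applies to $\chi_b$.

Suppose first that $\chi_a$ and $\chi_b$ take non-zero values of the
same sign. Choose $t'$ for which $\chi_b(t')$ has this sign and is
sufficiently small. We apply $(*)$ with $g_0=b(t')$ to an arc of
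$a^{-1}$. This gives
\[
 b(t_n+\tau)\,a(s)^{-1}a(s_n+\sigma)=b(t'),
\]
that is, $a[s,s_n+\sigma]=b[t_n+\tau,t']$.

In the remaining case, $\chi_a$ and $\chi_b$ take values of opposite
signs, so $|\chi(1)|<1$. Since $a(s_n),b(t_n)\to1$, the function
$\chi(b(t)a(s)^{-1})-\chi(1)$ takes both signs on some segment of the
$st$-plane. We apply $(*)$ with $g_0=1$ and
$X_n(\tau)=b(t_n-\tau)^{-1}$. This gives
$a[s,s_n+\sigma]=b[t,t_n-\tau]$.

In both cases, $s$ and $\sigma$ stay bounded, so \eqref{eq:inj} fails
for large $n$.
\end{proof}

By symmetry, we may assume that {\it $a$ does not accumulate on a
great circle}. We use the normalization of Section~\ref{sec:ret}. Take
unit vectors $\xi_1,\xi_2\in P$ such that $C_b$ is spanned by $\xi_1$
and $-\xi_2$, and
\[
 c_a=p_1\xi_1+p_2\xi_2\qquad(p_1,p_2\ge0).
\]
Then $p_1+p_2\ge1$.

\begin{Lemma}\label{lem:spot}
There is $\mu\in(0,1/4)$ such that, for each $\ell\in(0,1)$, there are
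arbitrarily large $s$ satisfying
\begin{equation}\label{eq:spot}
 \int_{s-\ell}^sp_1\ge2\mu\ell,\qquad \int_s^{s+\ell}p_2\ge2\mu\ell.
\end{equation}
\end{Lemma}

\begin{proof}
If $\int_s^{s+1}p_1$ or $\int_s^{s+1}p_2$ tended to zero as
$s\to\infty$, then $a$ would accumulate on a great circle. So we can
choose $\mu$ such that both upper limits exceed $6\mu$. In particular,
the first inequality in \eqref{eq:spot} holds for arbitrarily large
$s$.

If it holds at $s$ and the second one fails there, then the first one
holds at $s+\ell$. So if the lemma were false, a half-line would be
tiled by intervals of length $\ell$ on which $\int p_2<2\mu\ell$. This
contradicts the choice of $\mu$.
\end{proof}

We set
\[
 L_0:=3\ell/\kappa,\qquad L:=2L_0/p_0,\qquad
 R:=[-\ell,\ell]\times[-L,L],\qquad o:=-\mu\ell(\xi_1-\xi_2).
\]
Take $s_n\to\infty$ satisfying \eqref{eq:spot} and
$s_{n+1}-s_n>2\ell$. After passing to a subsequence and translating,
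$a(s_n+u)$ converges uniformly on $[-\ell,\ell]$ to a curve $A(u)$
with $A(0)=1$. For $t,\tau$ with $|b[t,\tau]-1|\le\delta$, we call
\[
 F_n^{t,\tau}(u,v):=f(s_n+u,\tau+v)\,b(t)\qquad((u,v)\in R)
\]
a {\it sheet}. Since the mean curvature may be unbounded, the
following uniform statement needs a proof.

\begin{Lemma}\label{lem:graph}
If $\ell$ and then $\delta$ are sufficiently small, there is an open
disk $\Omega\subset P$ centered at $o$ such that, for large $n$, each
sheet $F$ has the following properties.
\begin{enumerate}
\item The curve $\Pi F(\partial R)$ misses $\Omega$. Each point of
$\Omega$ has exactly one preimage under $\Pi F$, and this preimage
satisfies $0<v<L_0$.
\item Over $\Omega$, the sheet is the graph $z=H$ of a smooth function
with $|\nabla H|\le1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We set $\alpha(u):=\int_{s_n}^{s_n+u}c_a$ and
$\beta(v):=\int_\tau^{\tau+v}c_b$. By \eqref{eq:short},
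\begin{equation}\label{eq:model}
 \Pi F=\alpha(u)-\beta(v)+O(\ell^2+\delta+|a(s_n)-1|).
\end{equation}
We use coordinates with respect to $\xi_1,\xi_2$. By \eqref{eq:spot},
both coordinates of $\alpha(\ell)-o$ and of $o-\alpha(-\ell)$ are at
least $\mu\ell$. The two coordinates of $\beta(v)$ have opposite
signs, and those of $\alpha(u)$ have the same sign.

It follows that $\alpha(u)-\beta(v)-o$ has a coordinate of modulus at
least $\mu\ell$ if $u=\pm\ell$ or $v\le0$. If $|v|\ge L_0$, its length
is at least $\ell$, by \eqref{eq:short}. So on these sets its length
is at least $3\rho\ell$, where $\rho>0$ does not depend on $\ell$.

Deform $\alpha$ linearly to its chord and $\beta$ linearly to
$v(\xi_1-\xi_2)$. Taking $\kappa$ no larger than the cosine of half
the angle of $C_b$, we see that the estimates on $\partial R$ persist.
The result is a parallelogram containing $o$. Thus $\alpha-\beta$ has
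degree $\pm1$ at $o$.

We make the error in \eqref{eq:model} less than $\rho\ell$, and let
$\Omega$ have radius $2\rho\ell$. Then $\Pi F$ has degree $\pm1$ over
$\Omega$. By \eqref{eq:f}, $F$ is close to $1$ and its normal is close
to $k$. So $\Pi F$ is a local diffeomorphism, and both assertions
follow.
\end{proof}

We fix $\ell$ and $\delta$ so small that Proposition~\ref{prop:ret}
also applies. We may further assume that \eqref{eq:mono} holds for all
the chords of $b$ used below. By \eqref{eq:short}, we may also assume
that
\begin{equation}\label{eq:hor}
 |\Pi a[s,s']|\ge\kappa|s'-s|/2\qquad(|s'-s|\le2L),
\end{equation}
and likewise for $b$. Then $\phi_m(t)-t>2L$, by \eqref{eq:mono}.

For $t\in J_m$, we write $H_n^t$ and $\tilde H_n^t$ for the heights of
the sheets with $\tau=t$ and $\tau=\phi_m(t)$, respectively. The former
is defined for all $t\in\R$. Since $f$ is injective, {\it for each $t$
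the graphs of these functions are mutually disjoint}.

\begin{Lemma}\label{lem:touch}
Consider a sequence of pairs of disjoint graphs as above, with the same
$t$ within each pair. Suppose that the difference of their heights at
a fixed point $o'\in\Omega$ tends to zero. Then there are points of
the two graphs over points tending to $o'$, coming from $f(s,r)$ and
$f(\tilde s,\tilde r)$, with the following property. If always
$|s-\tilde s|\le2L$, or always $|r-\tilde r|\le2L$, then
\[
 a[s,\tilde s]\to1,\qquad b[r,\tilde r]\to1.
\]
\end{Lemma}

\begin{proof}
Let $\Delta>0$ be the difference of the heights. We minimize
$\Delta+|\cdot-o'|^2$ on a fixed closed disk around $o'$. The minimum
points tend to $o'$, and both $\Delta$ and $\nabla\Delta$ tend to zero
there. So $|f(s,r)-f(\tilde s,\tilde r)|$ and
$|\nu(s,r)-\nu(\tilde s,\tilde r)|$ tend to zero.

By \eqref{eq:f}, the chord $h:=a[s,\tilde s]$ then satisfies
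\[
 h-b[r,\tilde r]\to0,\qquad hk-kh\to0.
\]
Thus $\Pi h\to0$, and \eqref{eq:hor} gives the conclusion.
\end{proof}

Let $\Omega'$ be the disk concentric with $\Omega$ of half its radius.
Let $(u_n(t),v_n(t))$ be the preimage of $o$ under $\Pi F_n^{t,t}$.
The function $v_n$ is continuous and $0<v_n<L_0$. Hence each of the
equations
\begin{equation}\label{eq:anchor}
 t+v_n(t)=t_m^0,\qquad t+v_n(t)=t_m^1
\end{equation}
has a solution $t\in J_m$. By \eqref{eq:ret}, such a solution
satisfies
\begin{equation}\label{eq:window}
 0<\phi_m(t+v_n(t))-\phi_m(t)<L.
\end{equation}

\begin{Lemma}\label{lem:squeeze}
There are indices $m=m(n)$ such that $\tilde H_n^t-H_n^t\to0$ as
$n\to\infty$, uniformly on $\Omega'$ and in $t\in J_{m(n)}$.
\end{Lemma}

\begin{proof}
Fix $n$. The compact arcs $a([s_n-\ell,s_n+\ell])$ and
$a([s_{n+1}-\ell,s_{n+1}+\ell])$ are disjoint. So
Lemma~\ref{lem:touch} gives
\[
 \inf_{t\in\R}|H_n^t(o)-H_{n+1}^t(o)|>0.
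\]
We assume that $H_n^t>H^t_{n+1}$, the other case being symmetric.

Let $t$ solve the first equation in \eqref{eq:anchor}. By
\eqref{eq:window}, the sheet $F_n^{t,\phi_m(t)}$ passes within
$|g_m(t_m^0)-1|$ of the point of $F_n^{t,t}$ over $o$. So
$\tilde H_n^t(o)-H_n^t(o)\to0$ as $m\to\infty$, and
$\tilde H_n^t(o)>H_{n+1}^t(o)$ for large $m$.

Since the graphs are disjoint, this inequality extends to the
connected set $J_m\times\Omega$. The same argument with $n$ and $n+1$
exchanged shows that $\tilde H^t_{n+1}<H^t_n$ there. Consequently,
\[
 H^t_{n+1}-H^t_n<\tilde H^t_n-H^t_n<\tilde H^t_n-\tilde H^t_{n+1}.
\]
The curves $a(s_n+\cdot)$ converge and the heights are uniformly
Lipschitz. So both outer terms tend to zero on $\Omega'$, uniformly in
$t$ and $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Fact~\ref{fact:BS}, it suffices to reach a contradiction in the
present setting. Let $t_n$ solve the second equation in
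\eqref{eq:anchor} for $m=m(n)$. Passing to a subsequence, we get
uniform limits
\[
 B(v):=\lim b[t_n,t_n+v],\qquad
 \tilde B(v):=\lim b[t_n,\phi_{m}(t_n)+v]\qquad(|v|\le L),
\]
and $(u_n(t_n),v_n(t_n))\to(u_*,v_*)$. The curves $A,B,\tilde B$ are
Lipschitz. Their velocities are weak limits, so almost everywhere they
lie in $C_a,C_b,C_b$, respectively, and have length at least $\kappa$.
We set
\[
 F(u,v):=A(u)B(v)^{-1},\qquad
 V:=\{v\in(-L,L)\,;\,B(v)\notin\tilde B([-L,L])\}.
\]

The open set $V$ contains $v_*$. Indeed, suppose that
$B(v_*)=\tilde B(\tilde v)$. Then
$b[t_m^1,\phi_m(t_n)+\tilde v]\to1$. By \eqref{eq:mono} and
\eqref{eq:window}, we get $\phi_m(t_m^1)-\phi_m(t_n)\to\tilde v$. So
$g_m(t_m^1)\to1$, contrary to Proposition~\ref{prop:ret}.

We claim the following: {\it if $\Pi F(u,v)=o$ and $v\in V$, then the
velocities of $A$ near $u$ and of $B$ near $v$ are parallel to one and
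the same edge of $C_b$.}

By Lemma~\ref{lem:graph}, $(u,v)$ is interior to $R$. Take a closed
rectangle $Q=Q_1\times Q_2$ around it such that $Q_2\subset V$ and
$\Pi F(Q)\subset\Omega'$. Suppose that $\int_{Q_1}c_A$ and
$\int_{Q_2}c_B$ are independent. The Jacobian of $\Pi F_n^{t_n,t_n}$
has constant sign and modulus at least $|\det(c_a,c_b)|/2$. So its
integral over $Q$ stays away from zero.

Hence the Lipschitz loop $\Pi F(\partial Q)$ has non-zero signed area.
It therefore has non-zero winding number around some point
$o'\in\Omega'$ not on the loop. For large $n$, a fixed disk around
$o'$ is contained in $\Pi F_n^{t_n,t_n}(Q)$. Lemmas~\ref{lem:squeeze}
and \ref{lem:touch} now show that $B(Q_2)$ meets $\tilde B([-L,L])$,
which is impossible.

Thus the two integrals are parallel. They lie in $C_a$ and $C_b$, so
they lie on edges of these cones. Since edges are extreme rays, the
claim follows.

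Let $\xi$ be the unit vector along the edge given by the claim at
$(u_*,v_*)$. Near this point,
\[
 F(u,v)=A(u_*)\exp\bigl((\theta_1(u)-\theta_2(v))\xi\bigr)B(v_*)^{-1},
\]
where $\theta_1,\theta_2$ are monotone and
$\kappa\le|\theta_1'|,|\theta_2'|\le1$. So $F$ is constant along a
graph $u=u(v)$ with Lipschitz constant $1/\kappa$. By the claim, this
graph continues over the whole component $(v_1,v_2)$ of $V$ containing
$v_*$, always with the same $\xi$.

Since $\Pi F=o$ along the graph, it stays away from $\partial R$.
Therefore $v_1,v_2\in(-L,L)\setminus V$, and $B|_{[v_1,v_2]}$ is a
short arc of a great circle with velocity parallel to $\xi$. Its ends
are of the form $\tilde B(\tilde v_1)$ and $\tilde B(\tilde v_2)$.

It follows that $\langle\tilde B\xi\tilde B^{-1},k\rangle$ takes the
same value at $\tilde v_1$ and $\tilde v_2$. Its derivative is
\[
 2\det(c_{\tilde B},\xi)\,\langle\tilde Bk\tilde B^{-1},k\rangle.
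\]
The determinant does not change sign, because $\xi$ spans an edge of
$C_b$. The last factor is positive, because $\tilde B$ is close to
$1$. So $c_{\tilde B}$ is parallel to $\xi$ between $\tilde v_1$ and
$\tilde v_2$, and $\tilde B$ runs through the same short arc as $B$.
In particular, it passes through $B(v_*)$. This contradicts
$v_*\in V$.
\end{proof}

\appendix
\section{The Bianchi-Spivak representation}

We have used the following classical theorem.

\begin{Fact}[Bianchi; see {\cite[Chapter 7]{Sp}} and \cite{K1}]
\label{fact:BS}
Let $f:M^2\to S^3$ be a complete, simply connected flat surface. Then
there are global coordinates $(s,t)\in\R^2$ on $M^2$ and a regular
pair $(a,b)$ for which \eqref{eq:f} holds. The coordinate curves are
the asymptotic curves of $f$.
\end{Fact}

We indicate how this matches the usual statement. The shape operator
has determinant $-1$. By the Codazzi equation, the two unit asymptotic
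vector fields commute. They are complete, so they define global
coordinates in which the fundamental forms are
\[
 ds^2+2\cos\omega\,ds\,dt+dt^2,\qquad 2\sin\omega\,ds\,dt
 \qquad(\sin\omega\ne0).
\]
Flatness means that $\omega_{st}=0$, so
$\omega=\omega_2(t)-\omega_1(s)$. Define horizontal curves by
\[
 c_a=\cos\omega_1\,i+\sin\omega_1\,j,\qquad
 c_b=-\cos\omega_2\,i-\sin\omega_2\,j.
\]
Then \eqref{eq:f} has the same fundamental forms, so it is congruent
to $f$. Each isometry of $S^3$ is a composition of left and right
translations and possibly the inversion. These act on \eqref{eq:f} by
translating $a$ and $b$ on the left and by exchanging them.

\end{document}
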